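\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{Robustly Non-Statistical Maps\\ with Critical Points and Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct open sets of one-dimensional maps without physical measures. The maps act on the circle and have two turning points, near which the derivative is comparable to a prescribed power of the distance. Perturbations may move the critical values freely. Every map in the open set is topologically exact, and its time averages diverge at Lebesgue almost every point. In particular, there is a Lipschitz map with two turning points none of whose $C^2$-small perturbations has a physical measure. We also obtain open sets in which the physical measure sits on a null set, and open sets in which correlations decay only polynomially. The examples come from a renormalisation scheme with no unstable direction.
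\end{abstract}

\section{Introduction}

The aim of this paper is to show that intermittency, and with it the absence of physical measures, can be an \emph{open} property of one-dimensional maps with critical points or singularities. The doubly intermittent maps of Coates, Luzzatto and Muhammad \cite{CLM23} have two sticky fixed points. According to how sticky these are, such a map has a slowly mixing absolutely continuous probability measure, a physical measure on a fixed point, or no physical measure \cite{CLM23,CL24}. All three phenomena depend on a coincidence, the neutrality of a fixed point, which a small perturbation removes. We replace the fixed points by the orbits of two recurrent turning points, and arrange for the recurrence to \emph{correct itself} when the map is perturbed. Each of the three phenomena then occurs on an open set.

Section~\ref{sec:class} defines the space of maps, Section~\ref{sec:results} states the results, and Section~\ref{sec:lit} compares them with earlier work. In Section~\ref{sec:overview} we deduce the theorems from three propositions. These are proved in Sections~\ref{sec:model} and~\ref{sec:induced}.

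\subsection{Maps with Critical Points and Singularities}\label{sec:class}

Let $\T$ be a circle with two marked points $c_+,c_-$, and write $\mathfrak d(x)=\dist(x,\{c_+,c_-\})$. Throughout the paper we fix
\[
\text{a real number } k>0\qquad\text{and}\qquad\text{an integer } r>\max\{k,1/k\}.
\]
We consider continuous maps $g:\T\to\T$ with the following properties.
\begin{description}
\item[(A0)] Away from $c_\pm$, the map $g$ is $C^r$ with non-zero derivative. It has a local maximum at $c_+$ and a local minimum at $c_-$.
\item[(A1)] The turning points have order $k$: we have $|g'|\approx\mathfrak d^{\,k-1}$, and $|g^{(j)}|\lesssim\mathfrak d^{\,k-j}$ for $1\le j\le r$.
\end{description}
Here $a\lesssim b$ means that $a/b$ is bounded, and $a\approx b$ means $a\lesssim b\lesssim a$. The turning points are critical points if $k>1$, corners if $k=1$, and singularities with infinite derivative if $k<1$. We let
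\[
\mathfrak F:=\{g:\T\to\T\text{ satisfying (A0) and (A1)}\},
\]
with the metric which corresponds to (A1):
\begin{equation}\label{eq:metric}
d(f,g):=\sup_x\dist(f(x),g(x))+\max_{1\le j\le r}\ \sup_{x\ne c_\pm}\ \mathfrak d(x)^{j-k}\,|f^{(j)}(x)-g^{(j)}(x)|.
\end{equation}
No Markov property is assumed, and there is no condition on the critical values or on periodic points. The length of $\T$ and the positions of $c_\pm$ can be changed by a smooth conjugacy, so we will choose them conveniently.

\begin{rem}\label{rem:scope}
Condition (A1) defines the order by two-sided bounds, in the manner of the usual non-degeneracy conditions of non-uniformly expanding dynamics \cite{ABV00}. It is weaker than the exact power law of \cite{CLM23}. In our examples $|g'|/\mathfrak d^{\,k-1}$ oscillates between positive constants near $c_\pm$, and the proof depends on this. We therefore do not settle Palis' conjecture for smooth systems in the ordinary $C^r$ topology. In dimension one, that topology admits no open sets like ours, by density of hyperbolicity \cite{KSS07}.
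\end{rem}

\subsection{Statement of Results}\label{sec:results}

Let $e_n(x):=\frac1n\sum_{i=0}^{n-1}\delta_{g^i(x)}$. A probability measure $\mu$ is \emph{physical} if $e_n(x)\to\mu$ weakly on a set of positive Lebesgue measure. The map $g$ is \emph{non-statistical} if $e_n(x)$ diverges for Lebesgue almost every $x$. It is \emph{topologically exact} if every open interval has an iterate equal to $\T$. Our main result is the following.

\begin{mainthm}\label{thm:A}
There is a non-empty open set $\mathfrak U_*\subset\mathfrak F$ in which every map is topologically exact and non-statistical, and so has no physical measure. More precisely, every $g\in\mathfrak U_*$ has two distinct invariant probability measures $\mu_+,\mu_-$ such that, for Lebesgue almost every $x$, the set of limit points of $e_n(x)$ is the segment
\[
[\mu_-,\mu_+]:=\{a\mu_++(1-a)\mu_-:0\le a\le1\}.
\]
\end{mainthm}

The conclusion holds for \emph{every} map of $\mathfrak U_*$, and so for every parameter of every family which stays in $\mathfrak U_*$. Two special cases can be stated without the metric \eqref{eq:metric}.

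\begin{mainthm}\label{thm:B}
\begin{enumerate}
\item There is a Lipschitz map $f:\T\to\T$, which is $C^\infty$ away from two turning points and has $|f'|$ bounded away from zero, such that $f+u$ is non-statistical for every function $u:\T\to\R$ of sufficiently small $C^2$ norm.
\item For every integer $\nu\ge1$ there is a $C^\nu$ map $f:\T\to\T$, with two critical points of finite order, such that $h_1\circ f\circ h_2$ is non-statistical for all diffeomorphisms $h_1,h_2$ which are sufficiently $C^{\nu+1}$-close to the identity.
\end{enumerate}
\end{mainthm}

The other two regimes of doubly intermittent maps are also robust in $\mathfrak F$.

\begin{mainthm}\label{thm:C}
There is a non-empty open set $\mathfrak U_+\subset\mathfrak F$ in which every map is topologically exact and has a physical measure whose basin has full Lebesgue measure and whose support has zero Lebesgue measure.
\end{mainthm}

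We say that an invariant probability measure $\mu$ \emph{mixes with rate $\alpha$} if for every Lipschitz $\varphi$ there is $C_\varphi$ such that
\begin{equation}\label{eq:mix}
\Big|\int\varphi\cdot\psi\circ g^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C_\varphi\|\psi\|_\infty\,n^{-\alpha}
\qquad\text{for all }\psi\in L^\infty(\mu),\ n\ge1.
\end{equation}

\begin{mainthm}\label{thm:D}
There are a non-empty open set $\mathfrak U_0\subset\mathfrak F$ and $\alpha_0<\infty$ such that every $g\in\mathfrak U_0$ has an invariant probability measure, equivalent to Lebesgue, which mixes with rate $1$ but not with rate $\alpha_0$.
\end{mainthm}

\subsection{Examples and Literature Review}\label{sec:lit}

Palis conjectured that systems with finitely many physical measures, describing almost every orbit, are dense \cite{Pal00}. Ruelle \cite{Rue01} and Takens \cite{Tak08} asked whether divergence of time averages on a set of positive measure can nevertheless be persistent.

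The classical example is Bowen's eye \cite{Tak94}, which needs two saddle connections. Such cycles persist when perturbations are required to preserve the faces of a simplex \cite{Gau92}. Non-statistical maps exist in the quadratic family \cite{HK90}, where they form a null set \cite{Lyu02}. They also exist among rational maps \cite{Tal22} and partially hyperbolic diffeomorphisms \cite{CYZ20}. Wandering domains with divergent averages were found in \cite{CV01}, and they occur for \emph{dense} subsets of Newhouse domains \cite{KS17,BB23}.

The closest work concerns maps with several neutral fixed points. Aaronson, Thaler and Zweim\"uller \cite{ATZ05} proved almost sure divergence for such maps; see \cite{CMT24,CS26} for finer results. Coates and Luzzatto \cite{CL24} classified the maps of \cite{CLM23}. They showed that the non-statistical ones persist under perturbations in that class which are supported away from the fixed points and the discontinuity. They also showed that these maps do not form an open set for the distance $\|f-g\|_{C^1}$. In Theorem~\ref{thm:B}(1) the perturbation is arbitrary, subject only to $\|f-g\|_{C^2}$ being small. We know of no published example of a topologically mixing non-statistical map with this property.

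Several ingredients of the proof are borrowed. We describe the dynamics near a turning point by a random walk on scales, as is done for Fibonacci maps in \cite{BKNS96}. Bruin and Todd \cite{BT15} control such a walk by prescribing the map separately at each scale. Zweim\"uller \cite{Zwe02} lets two neutral points dominate on alternating ranges of scales. The idea of a hierarchy in which each level cancels the errors of the previous one comes from fault-tolerant computation \cite{Gac01,KL05}. The new step is the cancellation in Lemma~\ref{lem:cancel}, and the stability of the renormalisations which follows from it (Proposition~\ref{prop:renorm}).

\section{Overview of the proof}\label{sec:overview}

We take $\T=\R/\ell\mathbb Z$ with $\ell$ large, $c_\pm=\pm7$, and use the coordinates $\chi_\pm(x):=\pm(7+x)$ around $c_\pm$. The construction has four constants, chosen in this order:
\begin{itemize}
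\item a small absolute constant $\sigma$, which determines $\ell:=100/\sigma$ and $p:=\sigma/13$;
\item a large integer $m\ge3/p$;
\item a small scaling ratio $\lambda$;
\item a small radius $\delta$.
\end{itemize}
We put
\[
\eps:=\lambda^k,\qquad\kappa:=\min\{\eps,\lambda\},\qquad\tau:=\max\{\eps,\lambda\},\qquad\Lambda:=\tau^{-1/2},
\]
and assume that $\Lambda\ge(2m+2)^3$. Define times by
\begin{equation}\label{eq:times}
t_{-1}=t_0=1,\qquad t_{n+1}=(m+1)(t_n+t_{n-1}),\qquad\text{so that}\quad m^n\le t_n\le(2m+2)^n\quad(n\ge0).
\end{equation}

For each pair $\Omega=(\Omega_+,\Omega_-)$ of sets of positive integers we will construct a \emph{model map} $f_\Omega\in\mathfrak F$. Points at distance about $\lambda^n$ from $c_\pm$ are said to be at \emph{level} $n$. Level $n$ is \emph{open} at $c_\pm$ if $n\in\Omega_\pm$, and \emph{closed} otherwise. Orbits pass from an open level to the next one with probability about $p$, and from a closed level with much smaller probability. In the rest of this section $g$ is any map of $\mathfrak F$ with
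\[
d(g,f_\Omega)<\delta.
\]\subsection{Persistent recurrence}

The main step is to show that $g$ has the same pattern of recurrence as the model.

\begin{prop}\label{prop:blocks}
For $n\ge0$ there are intervals $J_n^\pm\ni g(c_\pm)$ with the following properties. Call an orbit segment $(z,gz,\dots,g^{t_n-1}z)$ with $z\in J_n^\pm$ a \emph{block of order $n$ at $c_\pm$}.
\begin{enumerate}
\item For $0\le i<t_n$, the interval $g^i(J_n^\pm)$ lies in $\chi_\pm([-6,6])$ and has length at most $11\cdot2^{-n}$.
\item For $n\ge1$, every block of order $n+1$ is a concatenation of $m+1$ blocks of order $n$ and $m+1$ blocks of order $n-1$, all at the same turning point.
\end{enumerate}
\end{prop}

Normally such a pattern is unstable. When the critical orbit returns to a window $\lambda$ times smaller, any error in its position is magnified by a negative power of $\lambda$. However, the error at level $n+1$ is a weighted sum of the errors made in the blocks of orders $n$ and $n-1$ which compose it. The weights have signs, because the map reverses orientation on one side of the turning point. We choose the model so that this sum vanishes for all polynomial errors of degree less than $r$. Passing to a smaller window contracts the remaining part of the error. The details are in Section~\ref{sec:model}.

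\begin{cor}\label{cor:mu}
There are distinct invariant probability measures $\mu_\pm$, supported in the closures of the orbits of $c_\pm$, such that the empirical measures of the blocks of order $n$ at $c_\pm$ converge to $\mu_\pm$, uniformly as $n\to\infty$.
\end{cor}

\begin{proof}
Let $\varphi$ be Lipschitz and let $\varphi_n$ be its average over the block of order $n$ which starts at $g(c_\pm)$. By (1), its average over any other block of order $n$ at $c_\pm$ is $\varphi_n+O(2^{-n})$. By (2),
\[
\varphi_{n+1}=\frac{t_n\varphi_n+t_{n-1}\varphi_{n-1}}{t_n+t_{n-1}}+O(2^{-n}).
\]
Hence $|\varphi_{n+1}-\varphi_n|\le\frac12|\varphi_n-\varphi_{n-1}|+O(2^{-n})$, and $\varphi_n$ converges. The limits define $\mu_\pm$. These measures are invariant because $t_n\to\infty$, and they have disjoint supports by (1).
\end{proof}

\subsection{The induced map}

The points $\pm14$ will be repelling fixed points of the model. Let $Y$ be the open arc bounded by their continuations for $g$ which does not contain $c_\pm$. Let $R$ be the first return time to $Y$, and let $G:=g^R$.

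\begin{prop}\label{prop:GM}
Almost every point of $\T$ enters $Y$, and almost every point of $Y$ returns. The map $G$ is a full branch Gibbs--Markov map: each branch is a diffeomorphism onto $Y$, with $|G'|\ge5/4$ and $|G''|\lesssim|G'|^2$. Moreover $g(Y)=\T$, some branch has $R=1$, and $|(g^i)'|\lesssim|G'|$ for $0\le i\le R$.
\end{prop}

We use the standard consequences \cite[Chapter~4]{Aar97}. The map $G$ has an ergodic invariant probability measure $\hat\mu$ with density bounded above and below, and the iterates of $G$ have uniformly bounded distortion. The measure $\sum_{n\ge0}g^n_*(\hat\mu|\{R>n\})$ is $g$-invariant, ergodic and equivalent to Lebesgue. It is finite exactly when $R$ is integrable.

Every open interval has an iterate which meets $Y$, and so contains a branch of some iterate of $G$. Since $g(Y)=\T$, the map $g$ is topologically exact. Preimages of null sets are null, so it is enough to study $e_n(x)$ for almost every $x\in Y$.

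\subsection{Orbit distribution estimates}

We call $(gx,\dots,g^{R(x)}x)$ the \emph{excursion} of $x\in Y$. Let $a_n^\pm$ and $b_n^\pm$ be the numbers of open and of closed levels at $c_\pm$ among $0,\dots,n-1$.

\begin{prop}\label{prop:tails}
For almost every $x\in Y$, the excursion after its first point is divided into segments called \emph{moves}. Each move has a level $n\ge0$ and length at most $t_{n+1}$. A move of level $n\ge1$ belongs to one of the turning points, and is a concatenation of blocks of order $n$ or $n-1$ at that point.

Let $V$ be the number of moves in the excursion, and $V_n^\pm$ the number of level $n\ge1$ at $c_\pm$. There is $q\in(0,1)$, independent of $g$, such that
\begin{align}
\Leb(V>j)&\lesssim2^{-j},\label{eq:T1}\\
\textstyle\int_YV_n^\pm\,dx&\lesssim2^{-a_n^\pm}\Lambda^{-b_n^\pm},\label{eq:T2}\\
\Leb(R\ge t_{n-1})&\gtrsim p^{\,a_n^\pm}q^{\,b_n^\pm}.\label{eq:T3}
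\end{align}
\end{prop}

Propositions~\ref{prop:GM} and~\ref{prop:tails} are proved in Section~\ref{sec:induced}. We now deduce the theorems.

\begin{lem}\label{lem:segment}
Suppose that $R$ is not integrable. Then for almost every $x$, all limit points of $e_n(x)$ lie in $[\mu_-,\mu_+]$. If in addition $\Omega_-=\emptyset$, then $e_n(x)\to\mu_+$ almost everywhere.
\end{lem}

\begin{proof}
Fix $n_0\ge1$. Let $\beta(x)$ be one plus the total length of the moves of level at most $n_0$ in the excursion of $x$. By \eqref{eq:T1}, $\beta$ is integrable. The ergodic theorem gives
\[
\sum_{i\le j}\beta\circ G^i\Big/\sum_{i<j}R\circ G^i\longrightarrow0\qquad\text{almost everywhere},
\]
so the times counted by $\beta$ have density zero. By Proposition~\ref{prop:blocks}(2), the rest of the orbit splits into blocks of order $n_0$ or $n_0+1$. Letting $n_0\to\infty$ and using Corollary~\ref{cor:mu} proves the first claim.

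If $\Omega_-=\emptyset$, then $\sum_nt_{n+1}\int V_n^-\,dx<\infty$ by \eqref{eq:T2}. We can therefore include all moves at $c_-$ in $\beta$, and only blocks at $c_+$ remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $n_j=j!$. Put the levels $n_j\le n<n_{j+1}$ in $\Omega_+$ when $j$ is even, and in $\Omega_-$ when $j$ is odd. Let $\mathfrak U_*$ be the $\delta$-ball around $f_\Omega$.

Let $j$ be even and $n=n_{j+1}$, so that $n_j=o(n)$. Consider the first $M:=\lceil(2/p)^n\rceil$ excursions of a point of $Y$. By \eqref{eq:T3},
\begin{equation}\label{eq:long}
\Leb(R\ge t_{n-1})\ge p^ne^{-o(n)}.
\end{equation}
The function $R$ is constant on the branches of $G$. By bounded distortion, the probability that all $M$ excursions are shorter than $t_{n-1}$ is at most
\[
\big(1-p^ne^{-o(n)}\big)^M\le\exp\big(-2^ne^{-o(n)}\big).
\]
By \eqref{eq:T2} and the invariance of $\hat\mu$, the probability that one of them contains a move at $c_-$ of level greater than $n$ is
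\[
\lesssim M\Lambda^{-(n-n_j)}\le2^{-n}e^{o(n)}.
\]
Finally, let $\beta$ be one plus the total length of the moves in an excursion which either have level at most $n_j$, or are at $c_-$ and have level at most $n$. By \eqref{eq:T1} and \eqref{eq:T2},
\[
\int\beta\,d\hat\mu\lesssim t_{n_j+1}+\sum_{n_j<i\le n}t_{i+1}\Lambda^{-(i-n_j)}=e^{o(n)}.
\]
By Markov's inequality, $\sum_{i<M}\beta\circ G^i$ exceeds $(5/(2p))^n$ with probability at most $(4/5)^ne^{o(n)}$.

These three probabilities are summable in $j$. So for almost every $x$ and all large even $j$, the first $M$ excursions have total length at least $t_{n-1}\ge(3/p)^{n-1}$. At most $(5/(2p))^n$ of their points lie outside blocks at $c_+$ of order at least $n_j$. By Corollary~\ref{cor:mu}, $\mu_+$ is a limit point of the empirical measures of $x$. Taking $j$ odd gives the same for $\mu_-$.

Since $mp\ge3$, \eqref{eq:long} shows that $R$ is not integrable, so Lemma~\ref{lem:segment} applies. The set of limit points is connected, because $e_{i+1}(x)-e_i(x)\to0$. It is therefore the whole segment.
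\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $f$ be the centre of $\mathfrak U_*$. By construction it is $C^\infty$ away from $c_\pm$. For (1), take $k=1$ and $r=2$. Then $d(f+u,f)\lesssim\|u\|_{C^2}$, and $f+u\in\mathfrak F$ when $u$ is small.

For (2), take $k=\nu+\frac12$ and $r=\nu+1$. Then $f$ is $C^\nu$ by (A1). The map $h_1\circ f\circ h_2$ is smoothly conjugate to $H\circ f$, where $H=h_2\circ h_1$. The chain rule and (A1) give $H\circ f\in\mathfrak F$ and $d(H\circ f,f)\lesssim\|H-\id\|_{C^r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Omega_+$ be the set of all positive integers and let $\Omega_-=\emptyset$. By \eqref{eq:T3}, $\int R\,dx\gtrsim(mp)^n$ for every $n$. Lemma~\ref{lem:segment} gives $e_n(x)\to\mu_+$ almost everywhere. Points of the support of $\mu_+$ never enter $Y$, so this support is a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
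Let $\Omega_\pm=\emptyset$. If an excursion has at most $n^2$ moves, all of level less than $n$, then $R\le1+n^2t_n$. So \eqref{eq:T1} and \eqref{eq:T2} give $\Leb(R>1+n^2t_n)\lesssim\Lambda^{-n}$. Together with \eqref{eq:times} and \eqref{eq:T3}, this yields
\[
t^{-b}\lesssim\Leb(R>t)\lesssim t^{-2},\qquad b:=\log(1/q)/\log m.
\]
Thus $g$ has an invariant probability measure $\mu$ equivalent to Lebesgue. For an induced map as in Proposition~\ref{prop:GM}, a tail $O(t^{-1-\alpha})$ implies mixing with rate $\alpha$ \cite{You99}. This gives rate $1$.

Now let $\varphi\ge0$ be a non-zero Lipschitz function supported in $Y$. By Melbourne's theorem \cite{Mel09}, if \eqref{eq:mix} holds for $\varphi$, then for each $\epsilon>0$
\[
\mu\Big(\Big|\int\varphi\,de_n(x)-\int\varphi\,d\mu\Big|>\epsilon\Big)=O(n^{-\alpha}).
\]
On $\{R>n\}$ we have $\int\varphi\,de_n(x)\le\|\varphi\|_\infty/n$. Hence $\alpha\le b$, and we can take $\alpha_0=b+1$.
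\end{proof}

\section{The Model and its Renormalisations}\label{sec:model}

In this section we construct $f_\Omega$ and prove Proposition~\ref{prop:blocks}. From now on, constants written $C$ or $O(\cdot)$ may depend on $k,r,\sigma,m$ but not on $\lambda$. Those written $O_\lambda(\cdot)$ or $\lesssim$ may also depend on $\lambda$. None depends on $n$, $\delta$, $\Omega$ or $g$. We put $N:=2m+1$.

\subsection{Topological Construction}

At each level the critical orbit alternates between two branches. We first choose its path, using the piecewise affine functions
\[
\bar F(x):=-3-2|x|,\qquad\bar S(x):=(4-|x|)/\sigma.
\]

\begin{lem}\label{lem:path}
For all large $m$ there are points $z_0,\dots,z_N$ with the following properties.
\begin{enumerate}
\item We have $z_0>0$ and $z_N=0$. For $j<N$, $z_{j+1}=\bar S(z_j)$ if $j$ is even and $z_{j+1}=\bar F(z_j)$ if $j$ is odd.
\item The numbers $|z_j|$ are distinct. They are within $\sigma$ of $4$ for even $j$, and within $\sigma$ of $1/2$ for odd $j<N$.
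\item The signs defined by $s_0=1$ and $s_{j+1}=-s_j\sign z_j$ satisfy $s_N=1$.
\item Among the even indices, and also among the odd ones, there are $r+1$ indices other than $0,N$ whose signs $s_j$ alternate when the $z_j$ are listed in increasing order.
\end{enumerate}
\end{lem}

The sign $s_j$ is the orientation of the composition of the first $j$ steps.

\begin{proof}
The map $\bar S\circ\bar F(x)=(1-2|x|)/\sigma$ sends each of the intervals $\pm[\frac{1-\sigma}2,\frac{1+\sigma}2]$ onto $[-1,1]$. So every word of $m$ signs is the itinerary of an orbit $z_1,z_3,\dots,z_{N-2}$ in these intervals which ends at $z_N=0$. Put $z_0=4-\sigma z_1$, and $z_{j+1}=\bar F(z_j)$ for odd $j<N$. The $|z_j|$ are distinct because these points reach $0$ after different numbers of steps. This gives (1) and (2).

Take $r+1$ distinct words of equal length. They define disjoint intervals, to which we assign signs alternately from left to right. Form the itinerary from an arbitrary initial segment, followed by these words with one free letter before each, and one more free letter at the end. A free letter can be chosen to give the following $s_j$ either value. We can therefore arrange (3), and (4) for odd indices $j\ge3$. For these $j$ we have $z_{j-1}=\sigma z_j-4$ and $s_{j-1}=s_j$, which gives (4) for even indices.
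\end{proof}

We write $v:=z_0$. It will be the critical value.

\subsection{Cancellation}

We now thicken each $z_j$ to a small parametrised interval. For an embedding $\theta$ and a function $u$, let
\[
\theta^*u:=\frac{u\circ\theta}{\theta'}
\]
be the pull-back of $u$ as a vector field.

\begin{lem}\label{lem:cancel}
For small $\lambda$ there are $C^\infty$ embeddings $\theta_0,\dots,\theta_N:[-6,6]\to\R$ with the following properties.
\begin{enumerate}
\item $\theta_0(y)=v+\eps(y-v)$ and $\theta_N(y)=\lambda y$.
\item $\theta_j=z_j+O(\tau)$ and $\kappa/C\le s_j\theta_j'\le\tau$. Each $\theta_j'$ is constant up to a factor $1+O(\tau)$.
\item For $0\le i\le r$ we have $|(\theta_j^*u)^{(i)}|\le C\tau^i\kappa^{-1}\|u\|_{C^r}$.
\item For every polynomial $Q$ of degree less than $r$,
\begin{equation}\label{eq:cancel}
\sum_{j\text{ even}}\theta_j^*Q\equiv0\qquad\text{and}\qquad\sum_{j\text{ odd}}\theta_j^*Q\equiv0.
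\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We define weights $\omega_j(\zeta)$ for $\zeta\in\R^{N+1}$ near $(z_0,\dots,z_N)$. Let $\mathcal I$ be the set of even indices or the set of odd indices, and let $\mathcal I_0\subset\mathcal I$ be given by Lemma~\ref{lem:path}(4). Put $\omega_0=\kappa/\eps$ and $\omega_N=\kappa/\lambda$, and put $\omega_j=s_j$ for the other $j\in\mathcal I\setminus\mathcal I_0$. For $j\in\mathcal I_0$ put
\[
\omega_j(\zeta):=\frac{\Gamma}{\prod_{i\in\mathcal I_0\setminus\{j\}}(\zeta_j-\zeta_i)}-\sum_{i\in\mathcal I\setminus\mathcal I_0}\omega_i\,L_j(\zeta_i),
\]
where the $L_j$ are the Lagrange basis polynomials for the nodes $(\zeta_j)_{j\in\mathcal I_0}$, and $\Gamma$ is a constant.

The first terms are $\Gamma$ times the coefficients of a divided difference of order $r$, which vanishes on $Q$. Also $\sum_{j\in\mathcal I_0}Q(\zeta_j)L_j=Q$. Therefore
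\begin{equation}\label{eq:weights}
\sum_{j\in\mathcal I}\omega_j(\zeta)\,Q(\zeta_j)=0.
\end{equation}
The coefficients of a divided difference alternate in sign, and $|\omega_i|\le1$ for $i\notin\mathcal I_0$. So we can choose $\Gamma$, and a neighbourhood of $(z_0,\dots,z_N)$, such that $s_j\omega_j\ge1$ there for all $j\in\mathcal I_0$. Both choices are independent of $\lambda$.

Let $\theta=(\theta_0,\dots,\theta_N)$ solve
\[
\theta_j'=\frac{\kappa}{\omega_j(\theta)},\qquad\theta_0(0)=v-\eps v,\qquad\theta_j(0)=z_j\quad(j\ge1).
\]
This gives (1). The right-hand side is $\tau$ times a vector field which is bounded, together with each of its derivatives, independently of $\lambda$. Hence for small $\lambda$ the solution exists on $[-6,6]$, and $\theta(y)=\Theta(\tau y)$ with each derivative of $\Theta$ bounded independently of $\lambda$. This gives (2). Finally,
\[
\theta_j^*u=\kappa^{-1}\omega_j(\theta)\,u(\theta_j).
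\]
So (3) follows from the chain rule, and (4) from \eqref{eq:weights}.
\end{proof}

We call the intervals $W_j:=|\theta_j([-6,6])|$, $j<N$, the \emph{windows}. They are disjoint for small $\lambda$. We also fix
\[
J:=[-\tfrac{11}2,\tfrac{11}2]\subset J':=[-\tfrac{23}4,\tfrac{23}4].
\]

\subsection{The Model Map}

\paragraph{The profile.} We define a continuous decreasing function $F$ on $[\lambda,1]$. On $[\lambda,6\lambda]$ we describe it through
\[
S(x):=\lambda^{-1}F(\lambda x),\qquad1\le x\le6.
\]
On the windows we prescribe
\begin{equation}\label{eq:windows}
F(|\theta_j|)=\theta_{j+1}\quad(j\text{ odd}),\qquad S(|\theta_j|)=\theta_{j+1}\quad(j\text{ even}).
\end{equation}
These pieces are decreasing, by the definition of the $s_j$. We also prescribe
\[
S(1)=\lambda^{-1}\theta_0(-5),\quad S(4-7\sigma)=6,\quad S(4+6\sigma)=-6,\quad F(6\lambda)=-3,\quad F(1)=-5.
\]
Affine interpolation gives the \emph{closed} profile. For the \emph{open} profile we require in addition that $S$ maps the \emph{funnel}
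\[
E:=[4-5\sigma,4-4\sigma]
\]
affinely, and decreasingly, onto the last window $W_{N-1}$. Note that $W_{N-1}$ is within $O(\tau)$ of $4$.

\paragraph{The map.} Fix a turning point and work in its coordinate $\chi_\pm$. For $|x|\le1$ put $f(x)=v-P(x)$. Here $P$ is the even function with $P(0)=0$ for which
\begin{equation}\label{eq:Fn}
F_n(x):=v-\eps^{-n}P(\lambda^nx),\qquad n\ge0,
\end{equation}
agrees on $[\lambda,1]$ with the open profile if level $n+1$ is open, and with the closed profile otherwise. The function $P$ is continuous, because $F(\lambda)=\theta_0(F(1))$. For $n\ge1$ we write
\[
S_n(x):=\lambda^{-1}F_{n-1}(\lambda x).
\]
Thus $S_n$ has a funnel exactly when level $n$ is open. For $4-7\sigma\le|x|\le4+6\sigma$ put $f(x)=S_0(x)$ modulo $\ell$, where $S_0(x):=S(|x|)$ comes from the closed profile.

Do this at both turning points, and put $f(\pm14)=\pm14$. Eight arcs remain, one of which is $Y$. Map each of them affinely, in the direction required by (A0), so that its image has length between $2\ell$ and $3\ell$ in the universal cover. The absolute value of the slope is greater than $2$ on $Y$, and greater than $1/\sigma$ on the other seven arcs.

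\paragraph{Smoothing.} We remove each break of the derivative, other than $c_\pm$, by a change in a small neighbourhood of it. The change preserves the value at the break, and nowhere decreases $|f'|$ by more than one per cent. To achieve this, raise $|f'|$ to a constant on a much smaller neighbourhood, and compensate by a slight decrease on each side. We use the same modifications at all scales, symmetrically about each turning point. We make them so local that \eqref{eq:windows} still holds on $J'$, and the funnel is unchanged on the preimage of $|\theta_{N-1}(J')|$.

The result is the model $f=f_\Omega$. From now on $P,F_n,S_n$ refer to the smoothed map. We extend $P$ to $[-7,7]$ as $v$ minus a lift of $f$, and \eqref{eq:Fn} then defines $F_n$ on that interval. The restrictions of the $F_n$ to $\{\lambda/2\le|x|\le7\}$ form a finite set of $C^\infty$ functions with non-zero derivative. Since $\eps=\lambda^k$, it follows that $f\in\mathfrak F$.

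For small $\sigma$ and $\lambda$, the definitions give the following bounds.
\begin{description}
\item[(M1)] Each window $W_j$ is mapped onto $\theta_{j+1}([-6,6])$, and each funnel onto $W_{N-1}$. On each of these intervals the derivative is at least half its mean, in absolute value.
\item[(M2)] Outside the interiors of the windows and of the funnel (if present), $|F_n'|>3/2$ on $[6\lambda,1]$ and $|S_n'|>1/(2\sigma)$ on $[1,6]$. For $n=0$ the second bound refers to $f'$, and it also holds on the seven arcs above.
\item[(M3)] For $n\ge1$ we have $|S_n'|>5/(4\lambda)$ at every point of $[1,6]$ where $|S_n|\ge6$.
\end{description}
Indeed, the windows lie within $O(\tau)$ of the graphs of $\bar F$ and $\bar S$. So as $\lambda\to0$ the absolute slopes of the affine pieces of $F$ on $[6\lambda,1]$ tend to $2$. Those of $S$ on $[4-7\sigma,4+6\sigma]$, apart from the funnel, have limits at least $5/(6\sigma)$. Those of $\lambda S$ on the two outer pieces have limits at least $4/3$.

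\subsection{Renormalisation Estimates}

Let $g\in\mathfrak F$ satisfy $d(g,f)<\delta$. We continue to work in the coordinate $\chi_\pm$, so that the turning point is $0$.

We first separate the displacement of the critical value from the change of shape. Define $h$ on $[-6,6]$ by
\[
g(x)=g(0)-P(h(x)),\qquad\sign h(x)=\sign x,
\]
and put $h_n(x):=\lambda^{-n}h(\lambda^nx)$. By \eqref{eq:metric}, the functions $\eps^{-n}(g(0)-g(\lambda^nx))$ and $v-F_n(x)$ are $O_\lambda(\delta)$-close in $C^r$ on $\{\lambda\le|x|\le6\}$. Therefore
\begin{equation}\label{eq:h}
h_n=\id+O_\lambda(\delta)\qquad\text{in }C^r(\{\lambda\le|x|\le6\}).
\end{equation}
Let $\iota_n(y):=g(0)+\eps^n(y-v)$. Then
\begin{equation}\label{eq:iota}
g(\lambda^nx)=\iota_n\circ F_n\circ h_n(x)\qquad\text{and}\qquad\iota_{n+1}=\iota_n\circ\theta_0.
\end{equation}

\begin{prop}\label{prop:renorm}
If $\lambda$ is small, and $\delta$ is small in terms of $\lambda$, then for every $n\ge0$
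\[
g^{t_n-1}\circ\iota_n=\lambda^n\Phi_n\quad\text{on }J,\qquad\text{where}\quad\|\Phi_n-\id\|_{C^r(J)}=O_\lambda(\sqrt\delta).
\]
\end{prop}

\begin{proof}
Put $\eta=\sqrt\delta$. We prove by induction that
\begin{equation}\label{eq:ind}
\sup_J|\Phi_n^{(r)}|\le\eta\qquad\text{and}\qquad\|\Phi_n-\id\|_{C^r(J)}\le2C_0\kappa^{-1}\eta,
\end{equation}
where $C_0\ge1$ is the constant in \eqref{eq:step} below. Since $\Phi_0$ is the translation by $g(0)-v$, this holds for $n=0$. Suppose that it holds up to $n$.

\emph{Step 1: the recursion.} Put $\Psi_0:=\Phi_0$, and $\Psi_n(y):=\lambda^{-1}\Phi_{n-1}(\lambda y)$ for $n\ge1$. Then $|\Psi_n^{(r)}|\le\eta$ on $J$ and $\|\Psi_n-\id\|_{C^r(J)}=O_\lambda(\eta)$. By \eqref{eq:iota},
\begin{equation}\label{eq:tilde}
\begin{aligned}
\tilde F_n(x)&:=\lambda^{-n}g^{t_n}(\lambda^nx)=\Phi_n\circ F_n\circ h_n(x)&&(\lambda\le|x|\le1),\\
\tilde S_n(x)&:=\lambda^{-n}g^{t_{n-1}}(\lambda^nx)=\Psi_n\circ S_n\circ h_n(x)&&(1\le|x|\le6).
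\end{aligned}
\end{equation}
For $n=0$ we use the second formula only near the windows. By \eqref{eq:times} and \eqref{eq:iota},
\begin{equation}\label{eq:rec}
\Phi_{n+1}=\lambda^{-1}\,\tilde S_n\circ(\tilde F_n\circ\tilde S_n)^m\circ\Phi_n\circ\theta_0.
\end{equation}
Let $u_j:=\Phi_n-\id$ for even $j$, and $u_j:=\Psi_n-\id$ for odd $j$. On $J'$ define
\[
U_j:=\theta_j^{-1}\circ(\id+u_j)\circ\theta_j\quad(0\le j\le N),\qquad H_j:=\theta_j^{-1}\circ h_n\circ\theta_j\quad(0\le j<N).
\]
These maps are $O_\lambda(\eta)$-close to the identity in $C^r$. So for small $\delta$, any composition of at most $2N+1$ of them sends $J$ into $J'$. On $\theta_j(J')$, the branch $F_n$ or $S_n$ used in \eqref{eq:rec} equals $\theta_{j+1}\circ\theta_j^{-1}$. Hence \eqref{eq:rec} is well defined on $J$, and
\begin{equation}\label{eq:factor}
\Phi_{n+1}=U_N\circ H_{N-1}\circ U_{N-1}\circ\dots\circ H_0\circ U_0.
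\end{equation}

\emph{Step 2: the factors.} Write $u_j=Q_j+\hat u_j$, where $Q_j$ is the Taylor polynomial of degree $r-1$ at $0$. The polynomial $Q_j$ depends only on the parity of $j$, and its coefficients are $O_\lambda(\eta)$. The remainder satisfies $\|\hat u_j\|_{C^r(J)}\le C\eta$, with $C$ \emph{independent of $\lambda$}, because $|u_j^{(r)}|\le\eta$. Taylor's formula for the smooth map $\theta_j^{-1}$, together with \eqref{eq:h}, gives
\[
U_j=\id+\theta_j^*Q_j+\theta_j^*\hat u_j+O_\lambda(\eta^2),\qquad H_j=\id+O_\lambda(\eta^2)\qquad\text{in }C^r(J').
\]

\emph{Step 3: the sum.} Let $X_j$ be the composition of the factors to the right of $U_j$ in \eqref{eq:factor}. Then $X_j=\id+O_\lambda(\eta)$ in $C^r(J)$, and
\[
\Phi_{n+1}-\id=\sum_{j=0}^N(\theta_j^*Q_j)\circ X_j+\sum_{j=0}^N(\theta_j^*\hat u_j)\circ X_j+O_\lambda(\eta^2)\qquad\text{in }C^r(J).
\]
The function $\theta_j^*Q_j$ is $O_\lambda(\eta)$ in $C^{r+1}$. Removing $X_j$ from the first sum therefore changes it by $O_\lambda(\eta^2)$ in $C^r$. What remains of that sum is zero, by \eqref{eq:cancel}.

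In the second sum, the chain rule bounds the $i$-th derivative of the $j$-th term by $\sup|(\theta_j^*\hat u_j)^{(i)}|+O_\lambda(\eta^2)$. By Lemma~\ref{lem:cancel}(3),
\begin{equation}\label{eq:step}
\sup_J|(\Phi_{n+1}-\id)^{(i)}|\le C_0\tau^i\kappa^{-1}\eta+O_\lambda(\eta^2),\qquad0\le i\le r.
\end{equation}
The constant $C_0$ depends only on $k,r,\sigma,m$.

We have $\kappa=\tau^{\max\{k,1/k\}}$ and $r>\max\{k,1/k\}$. So $C_0\tau^r\kappa^{-1}\le1/2$ for small $\lambda$. Then, for small $\delta$, the error term in \eqref{eq:step} is at most $\eta/2$. This proves \eqref{eq:ind} for $n+1$.
\end{proof}

By \eqref{eq:h} and \eqref{eq:tilde}, as $\delta\to0$ the maps $\tilde F_n$ and $\tilde S_n$ converge in $C^2$ to their counterparts for the model, \emph{uniformly in $n$}.

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Let $J_n^\pm=\iota_n(J)$. This interval contains $g(0)=\iota_n(v)$. Statement (2) is the decomposition \eqref{eq:rec}.

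For (1), consider the maps $g^i\circ\iota_{n+1}$ on $J$, for $0\le i<t_{n+1}$. Suppose first that $n\ge1$. By \eqref{eq:iota} and \eqref{eq:rec}, each of them has the form $g^{i'}\circ\iota_{n'}\circ\vartheta$, with $n'\in\{n-1,n\}$ and $i'<t_{n'}$. Here $\vartheta:J\to J$ is $C^1$-close to some $\theta_j$ or $\lambda\theta_j$, so $|\vartheta'|\le2\tau\le1/4$. For $n=0$, each of these maps is itself $C^1$-close to some $\theta_j$. Since $\iota_0$ is a small translation, induction gives
\begin{equation}\label{eq:small}
g^i\circ\iota_n(J)\subset[-6,6]\qquad\text{and}\qquad|(g^i\circ\iota_n)'|\le2^{-n}\qquad(0\le i<t_n).
\end{equation}
This proves (1).
\end{proof}

\section{The Induced Map}\label{sec:induced}

In this section we prove Propositions~\ref{prop:GM} and~\ref{prop:tails}. We first group the iterates of $g$ outside $Y$ into expanding moves.

\subsection{Expansion Estimates}

In the coordinate of each turning point, define the \emph{zones}
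\[
Z_n^F:=\{6\lambda^{n+1}<|x|\le\lambda^n\}\quad(n\ge0),\qquad Z_n^S:=\{\lambda^n<|x|\le6\lambda^n\}\quad(n\ge1).
\]
The rest of $\T\setminus(Y\cup\{c_\pm\})$ forms one more zone $Z_0^S$. Points of $Z_n^F$ and $Z_n^S$ have level $n$, and we give points of $Y$ level $0$. We ignore the countable set of preimages of $c_\pm$.

By continuity, there are compact intervals $W_j^\circ\subset\operatorname{int}W_j$ and $E^\circ\subset\operatorname{int}E$ such that (M2) holds outside their interiors. We take them large enough to contain $|\theta_j(J')|$ and the preimage in $E$ of $|\theta_{N-1}(J')|$, respectively.

For $x\notin Y$ at level $n$ we now define an iterate $T(x)$. Its time is determined by the branches \eqref{eq:tilde} applied to the rescaled point $\xi=\lambda^{-n}x$. In each case the stated bound holds for small $\delta$, by (M1)--(M3) and the uniform convergence of $\tilde F_n$ and $\tilde S_n$.
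\begin{description}
\item[(a)] If $|\xi|\in W_j^\circ$, apply the remaining $N-j$ branches of the path. The image has level at least $n+1$, and $|T'|\ge\lambda/(C\tau)$.
\item[(b)] If level $n$ is open and $|\xi|\in E^\circ$, apply $\tilde S_n$ twice. The image has level at least $n+1$, and $|T'|\ge\lambda/\sigma$.
\item[(c)] At the other points of $Z_n^F$, apply $\tilde F_n$. The image lies in $Z_n^S$, and $|T'|\ge5/4$.
\item[(d)] If $n\ge1$, $x\in Z_n^S$ and $|\tilde S_n(\xi)|>6$, apply $\tilde S_n$. The image has level $n-1$, and $|T'|\ge5/(4\lambda)$.
\item[(e)] At the other points of $Z_n^S$, apply $\tilde S_n$, or simply $g$ if $n=0$. The image has level at least $n$, and $|T'|\ge1/(2\sigma)$.
\end{description}
For (a) and (b), note that the model sends the whole window or funnel onto $[-6\lambda,6\lambda]$, and that $|W_j|\le12\tau$ and $|E|=\sigma$. Only case (e) with $n=0$ can lead to $Y$, or from the coordinate neighbourhood of one turning point to that of the other.

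If $T(x)=g^t(x)$, we call $(gx,\dots,g^tx)$ a \emph{move} of level $n$. It has length at most $t_{n+1}$. For $n\ge1$ it is a concatenation of blocks of order $n$ or $n-1$, by \eqref{eq:iota}. Only its last point can lie in $Y$.

If $x$ has level $n$ and $T(x)$ has level $n'$, then in all cases
\begin{equation}\label{eq:exp}
\lambda^{n-n'}|T'(x)|\ge\tfrac54\qquad\text{and}\qquad|T''(x)/T'(x)|\lesssim\lambda^{-n}.
\end{equation}
Here $T'$ and $T''$ are the derivatives of the iterate of $g$ used at $x$. The second bound holds because, after rescaling, $T$ is a composition of at most $N$ maps which are $C^2$-close to members of a finite set.

\subsection{Distribution and Tail Estimates}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
\emph{Upper bounds.} Under each of the cases (b)--(e), a point has at most $K:=50$ preimages in a given zone. Indeed there are at most two, except in $Z_0^S$, where each of the seven long arcs contributes at most four. Under case (a) there are at most $4N$.

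Put $A:=10K$ and $B:=20KA$. Take $\sigma$ so small that $16\sigma KA+4\sigma KAB\le1/5$, and $\lambda$ so small that $\Lambda\ge B$. Note that $\lambda\Lambda\le\tau^{1/2}\le1/2$. At each turning point define weights
\[
w_n:=B^{a_n^\pm}\Lambda^{b_n^\pm},\qquad w(Z_n^S):=w_n,\qquad w(Z_n^F):=Aw_n.
\]
For a function $\rho\ge0$ on $\T\setminus Y$, put
\[
\|\rho\|:=\sum_Zw(Z)\,\lambda^{n(Z)}\sup_Z\rho,\qquad\mathcal L\rho(z):=\sum_{T(x)=z}\frac{\rho(x)}{|T'(x)|}\quad(z\notin Y),
\]
where $n(Z)$ is the level of the zone $Z$. We claim that
\begin{equation}\label{eq:L}
\|\mathcal L\rho\|\le\tfrac12\|\rho\|.
\end{equation}

Fix a zone $Z$ and one of the five cases. Its contribution to $\|\mathcal L\rho\|$ is at most the term of $Z$ in $\|\rho\|$, multiplied by
\[
\frac{\text{maximal number of preimages}}{\inf|T'|}\ \sum_{Z'}\lambda^{n(Z')-n(Z)}\,\frac{w(Z')}{w(Z)},
\]
where $Z'$ runs over the zones that can be reached. We have $B\le w_{n+1}/w_n\le\Lambda$, with $w_{n+1}/w_n=B$ at an open level. So these factors are at most
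\begin{align*}
\text{(a)}&\quad4N\cdot\frac{C\tau}\lambda\cdot2A\sum_{i\ge1}(\lambda\Lambda)^i=O(\tau^{1/2}),\\
\text{(b)}&\quad K\cdot\frac\sigma\lambda\cdot2A\sum_{i\ge1}\lambda B(\lambda\Lambda)^{i-1}\le4\sigma KAB,\\
\text{(c)}&\quad K/A=1/10,\\
\text{(d)}&\quad2KA/B=1/10,\\
\text{(e)}&\quad K\cdot2\sigma\cdot4A\sum_{i\ge0}(\lambda\Lambda)^i\le16\sigma KA.
\end{align*}
In (e) we allowed for zones at both turning points. For small $\lambda$ the total is at most $1/2$, which proves \eqref{eq:L}.

Bounded functions have finite norm, because $\lambda\Lambda\le1/2$. Also $\int_Z\rho\,dx\lesssim\lambda^{n(Z)}\sup_Z\rho$. Hence
\[
\int\mathcal L^j\rho\,dx\lesssim2^{-j}\|\rho\|\qquad\text{and}\qquad\sum_{j\ge0}\int_Z\mathcal L^j\rho\,dx\lesssim\frac{\|\rho\|}{w(Z)}.
\]
Taking $\rho=1$ shows that almost every point enters $Y$. Now take for $\rho$ the density of $g_*(\Leb|Y)$ on $\T\setminus Y$, which is bounded. The first estimate then gives \eqref{eq:T1}, and the second gives \eqref{eq:T2}.

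\emph{Lower bound.} Fix a turning point. If level $i$ is closed, let $D_i:=|\theta_{N-1}(J)|$. If it is open, let $D_i$ be the preimage of that interval in the funnel. In both cases $D_i\subset(3,5)$, and the corresponding move of the model sends $\lambda^iD_i$ onto $\lambda^{i+1}J$. By Lemma~\ref{lem:cancel}(2), its derivative has absolute value at most $C\lambda/\kappa$ in the closed case, and $(12+O(\tau))\lambda/\sigma$ in the open case.

So for small $\delta$, the image $T(\lambda^iD_i)$ contains $\lambda^{i+1}D_{i+1}$. On $\lambda^iD_i$ we have $|T'|\le\lambda/p$ if level $i$ is open, and $|T'|\le\lambda/q$ if it is closed, where $q:=\kappa/(2C)$. Also $g(Y)\supset D_0$. Pulling $\lambda^nD_n$ back along this chain gives an interval in $Y$ of length $\gtrsim p^{a_n^\pm}q^{b_n^\pm}$. The excursion of each of its points contains a move of level $n$, which has length at least $t_{n-1}$. This proves \eqref{eq:T3}.
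\end{proof}

\subsection{Distortion Estimates}

\begin{proof}[Proof of Proposition~\ref{prop:GM}]
We have just seen that almost every point enters $Y$, and $R$ is finite almost everywhere by \eqref{eq:T1}. By construction $g(Y)$ wraps around $\T$ more than twice. So $g(Y)=\T$, and some branch has $R=1$.

Let $x\in Y$ have return time $t$, and let $I$ be the component of $g^{-t}(Y)$ which contains $x$. The endpoints of $Y$ are fixed, so none of $I,g(I),\dots,g^t(I)$ contains one of them. Hence $I\subset Y$ and $R=t$ on $I$. By \eqref{eq:small}, the orbits of the turning points avoid $\overline Y$. Hence $g^t:I\to Y$ is a diffeomorphism.

Put $x_0=x$, $x_1=g(x)$ and $x_{i+1}=T(x_i)$, until $x_L=G(x)$. Let $n(i)$ be the level of $x_i$. If we write $T=g$ for the first step, then \eqref{eq:exp} holds for that step too. Since $n(L)=0$,
\begin{equation}\label{eq:back}
|(T^{L-i})'(x_i)|\ge(5/4)^{L-i}\lambda^{-n(i)}.
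\end{equation}
In particular $|G'|\ge5/4$. By the chain rule, \eqref{eq:exp} and \eqref{eq:back},
\[
\frac{|G''(x)|}{|G'(x)|^2}\le\sum_{i<L}\Big|\frac{T''(x_i)}{T'(x_i)}\Big|\,\frac1{|(T^{L-i})'(x_i)|}\lesssim\sum_{i<L}(4/5)^{L-i}\lesssim1.
\]
This is a pointwise bound on the $C^2$ map $g^t|I$, so it does not matter that the division into moves depends on $x$.

Finally, \eqref{eq:iota} and \eqref{eq:small} show that every intermediate iterate in the move from $x_i$ has derivative $\lesssim\lambda^{-n(i)}$ at $x_i$. Together with \eqref{eq:back}, this gives $|(g^j)'(x)|\lesssim|G'(x)|$ for $0\le j\le R(x)$.
\end{proof}

\end{document}
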